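\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\title[Planar elliptic equations with drifts in $L^2$]{Planar elliptic equations with drifts in $L^2$: the Calder\'on problem and the structure of solutions}
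\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation
\[ -\Div(A\nabla u)+\bb\cdot\nabla u=0\quad\text{in }\Omega\subset\R^2, \]
where $A$ is measurable, uniformly elliptic and possibly nonsymmetric, and $\bb$ is an arbitrary vector field in $L^2$. On a bounded Lipschitz domain, we prove that two such equations have the same Dirichlet-to-Neumann map if and only if they differ by a quasiconformal change of variables and two explicit scalar gauges. In particular, $\bb$ is determined when $A$ is known, and a scalar $A$ and a divergence-free $\bb$ are determined simultaneously. We also prove that, in a simply connected domain, each individual solution satisfies a uniformly elliptic equation with no drift. This gives the Bers--Nirenberg representation and strong unique continuation at the critical exponent.
\end{abstract}

\maketitle

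\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{eq:E}\tag{$E$}
Lu:=-\Div(A\nabla u)+\bb\cdot\nabla u=0\quad\text{in }\Omega,
\end{equation}
where $\Omega$ is a domain in $\R^2$. The coefficients are real and measurable, and for some $0<\delta<1$ they satisfy
\begin{equation}\label{eq:adm}
\delta|\xi|^2\le A\xi\cdot\xi,\quad |A\xi|\le\delta^{-1}|\xi|\quad(\xi\in\R^2),\qquad \bb\in L^2(\Omega;\R^2).
\end{equation}
We call such a pair $(A,\bb)$ \emph{admissible}. No symmetry, smallness or divergence condition is imposed. The exponent $2$ is critical for scaling. It is also the natural exponent when $A$ is only measurable, because admissibility is preserved by quasiconformal changes of variables.

Solutions of \eqref{eq:E} in $W^{1,2}$ may be unbounded and nonunique; see Filonov \cite{Fil}. Kwon \cite{Kwon} showed that the Dirichlet problem is well posed in $W^{1,p}$, $p>2$, if $A$ has small mean oscillation, $\Div A\in L^2$, and $\Omega$ has small Lipschitz constant. He asked whether the condition on $\Div A$ is needed. Lee \cite{Lee} recently proved the weak maximum principle, and solvability in $W^{1,2+\eps}$ on Lipschitz domains, for all admissible pairs. Thus \eqref{eq:E} has a good class of solutions and a Dirichlet-to-Neumann map. We ask what effect the drift has on these solutions. Can it be recovered from their boundary behavior? Can it produce solutions of a kind that equations without drift do not have?

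The first question is the inverse problem of Calder\'on \cite{Cal}. For the planar equation $\Div(\gamma\nabla u)=0$, uniqueness was proved by Nachman \cite{Nac} for $\gamma\in W^{2,p}$, $p>1$, and by Brown--Uhlmann \cite{BU} for $\gamma\in W^{1,p}$, $p>2$. Two different scale-invariant classes were reached later, by different methods. Astala--P\"aiv\"arinta \cite{AP} treated $\log\gamma\in L^\infty$, and Astala--Lassas--P\"aiv\"arinta extended this to symmetric matrices \cite{ALP05} and to certain degenerate conductivities \cite{ALP16}. Nachman--Regev--Tataru \cite{NRT} treated $\log\gamma\in W^{1,2}_0$ through a nonlinear Plancherel theorem. Their equation is \eqref{eq:E} with $A=I$ and a gradient drift in $L^2$. General drifts were recovered by Cheng--Yamamoto \cite{CY} for $A=I$ and $\bb\in L^q$, $q>2$. See Imanuvilov--Uhlmann--Yamamoto \cite{IUY} for general operators with regular coefficients, and \cite{CW,Fei} for recent results on rough zeroth order terms. In dimension three, uniqueness fails for measurable conductivities according to the preprint \cite{OAI}.

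For the second question, the model is the representation of Bers--Nirenberg \cite{BN}: when $\bb=0$, a solution is a harmonic function composed with a quasiconformal map (see also \cite[Chapter 16]{AIM}). Alessandrini \cite{Ale} reduced equations with first order coefficients in $L^q$, $q>2$, to this case and deduced strong unique continuation. Such reductions use multipliers that are bounded above and below, and at $q=2$ the multipliers are in general unbounded. For the $\bar\partial$-equation with an $L^2$ coefficient, Baratchart--Borichev--Chaabi \cite{BBC} proved a similarity principle with an unbounded factor.

We answer both questions for all admissible pairs. Theorem \ref{thm:inverse} describes exactly which pairs have the same Dirichlet-to-Neumann map. On Lipschitz domains it contains the uniqueness theorems of \cite{AP,ALP05,CY,NRT}. As far as we know, the joint determination of a measurable $A$ and a general drift is new even for bounded drifts. Theorem \ref{thm:absorb} shows that a single solution, in contrast, cannot detect the drift. In a simply connected domain it also solves $\Div(\widetilde A\nabla u)=0$, where the ellipticity constants of $\widetilde A$ depend only on $\delta$ and $\|\bb\|_{L^2}$.

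Both proofs start by writing \eqref{eq:E} as $\Div(\sigma\nabla u)=0$ with the help of a positive solution of the adjoint equation. This device is well known for subcritical drifts (see the discussion in \cite{Lee}), and at the critical exponent it resembles the conservation law of Rivi\`ere \cite{Riv}. The matrix $\sigma$ is nonsymmetric, and it may be unbounded and degenerate. For the inverse problem we use the exponentially growing solutions and the topological argument of \cite{AP}, with isothermal coordinates as in \cite{ALP05}. The main difficulty is the behavior of these solutions at high frequency, whose proof in \cite{AP} depends on uniform ellipticity. We obtain it in Proposition \ref{prop:asymp} from an energy estimate for the logarithm of a modified solution. There the drift enters only as an additive error of finite $L^2$-norm, which is negligible at high frequency. Theorem \ref{thm:absorb} comes from an inequality for the flux through closed curves and the Hahn--Banach theorem. The duality step is modeled on the construction of bounded solutions of $\Div Y=f\in L^2$ in Bourgain--Brezis \cite{BB}.

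Section \ref{sec:main} fixes the notation and states the results. Section \ref{sec:law} contains the conservation law, and Section \ref{sec:cgo} the exponentially growing solutions. The two theorems are proved in Sections \ref{sec:inverse} and \ref{sec:absorb}. The last section does not depend on Sections \ref{sec:cgo} and \ref{sec:inverse}.

\section{Notation and main results}\label{sec:main}

We identify $\R^2$ with $\C$. The disc with center $z$ and radius $r$ is $B_r(z)$, and $B_r:=B_r(0)$, $\T:=\partial B_1$. The matrix $J$ is the rotation $J(\xi_1,\xi_2):=(-\xi_2,\xi_1)$. Every $2\times2$ matrix $M$ satisfies
\begin{equation}\label{eq:MJ}
MJM^T=M^TJM=(\det M)J.
\end{equation}
The principal branch of the logarithm is denoted by $\Log$. For a bounded open set $\Omega$ we put
\[ W^{1,2+}(\Omega):=\bigcup_{p>2}W^{1,p}(\Omega),\qquad W^{1,2-}(\Omega):=\bigcap_{1<s<2}W^{1,s}(\Omega). \]
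The spaces $W^{1,2\pm}_0$ are defined in the same way, and the subscript ``loc'' means membership on every relatively compact open subset. Functions in $W^{1,2+}_{\rm loc}$ are taken to be continuous. If $\Omega$ is Lipschitz, then $W^{1,2-}(\Omega)$ is an algebra contained in every $L^q(\Omega)$, $q<\infty$. By Trudinger's inequality it contains $e^\phi$ whenever $\phi\in W^{1,2}(\Omega)$. Moreover, for $p>2$ and $p':=p/(p-1)$, the form
\[ \cB_\Omega(u,g):=\int_\Omega A\nabla u\cdot\nabla g+(\bb\cdot\nabla u)g\,dx \]
is bounded on $W^{1,p}(\Omega)\times W^{1,p'}(\Omega)$, by the H\"older and Sobolev inequalities.

\begin{defn}
Let $(A,\bb)$ be admissible on $\Omega$.
\begin{enumerate}
\item A \emph{solution} of \eqref{eq:E} is a real function $u\in W^{1,2+}_{\rm loc}(\Omega)$ with $\cB_\Omega(u,g)=0$ for all $g\in C_c^\infty(\Omega)$.
\item Let $\Omega$ be bounded and Lipschitz. For $f\in W^{1,2+}(\Omega)$, let $u_f$ be the unique solution in $f+W^{1,2+}_0(\Omega)$ (see Proposition \ref{prop:dir}). The \emph{Dirichlet-to-Neumann map} is the form
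\[ \Lambda_{A,\bb}(f,g):=\cB_\Omega(u_f,g),\qquad f\in W^{1,2+}(\Omega),\quad g\in W^{1,2-}(\Omega). \]
\end{enumerate}
\end{defn}

This is the weak form of $\int_{\partial\Omega}(A\nabla u_f\cdot\bn)g\,ds$. It depends only on the traces of $f$ and $g$, and by density it is determined by its values on smooth functions.

We use standard facts on quasiconformal maps from \cite{AIM}. A quasiconformal homeomorphism $F$ of $\C$ and its inverse preserve null sets. By Bojarski's theorem for $F$ and $F^{-1}$, the functions $(\det DF)^{1+\eta}$ and $(\det DF)^{-\eta}$ are locally integrable for some $\eta>0$. Composition with $F$ preserves $W^{1,2}_{\rm loc}$. By H\"older's inequality it also preserves $W^{1,2+}_{\rm loc}$ and $W^{1,2-}_{\rm loc}$. The chain rule holds in each case. We write
\[ F_*A:=\frac{DF\,A\,DF^T}{\det DF}\circ F^{-1},\qquad F_*\bb:=\frac{DF\,\bb}{\det DF}\circ F^{-1}. \]
If $(A,\bb)$ is admissible, then so is $(F_*A,F_*\bb)$, with a different $\delta$.

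Our first theorem solves the inverse problem.

\begin{thm}\label{thm:inverse}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, and let $(A_1,\bb_1)$ and $(A_2,\bb_2)$ be admissible on $\Omega$. Then $\Lambda_{A_1,\bb_1}=\Lambda_{A_2,\bb_2}$ if and only if there are a quasiconformal homeomorphism $F$ of $\C$, equal to the identity outside $\Omega$, and real functions $\theta,h\in W^{1,2}_0(\Omega)\cap L^\infty(\Omega)$ such that
\begin{equation}\label{eq:gauge}
A_2=e^\theta F_*A_1+hJ,\qquad \bb_2=e^\theta\big(F_*\bb_1+(F_*A_1)^T\nabla\theta\big)-J\nabla h .
\end{equation}
If the symmetric parts of $A_1$ and $A_2$ are proportional at almost every point, then $F$ can be taken to be the identity.
\end{thm}

The function $\theta$ corresponds to multiplying the equation by $e^\theta$. The function $h$ moves a divergence-free part of the drift into the leading term. In the following two cases no ambiguity remains.

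\begin{cor}\label{cor:inverse}
In the setting of Theorem \ref{thm:inverse}, suppose that $\Lambda_{A_1,\bb_1}=\Lambda_{A_2,\bb_2}$.
\begin{enumerate}
\item[\rm(i)] If $A_1=A_2$, then $\bb_1=\bb_2$.
\item[\rm(ii)] If $A_j=a_jI$ and $\Div\bb_j=0$ in $\Omega$ for $j=1,2$, then $a_1=a_2$ and $\bb_1=\bb_2$.
\end{enumerate}
\end{cor}

\begin{rem*}
(i) By part (ii), boundary measurements determine both a measurable diffusivity and the velocity of an incompressible flow of finite kinetic energy. The domain need not be simply connected.

(ii) If $\bb_1=\bb_2=0$, multiplying the second identity of \eqref{eq:gauge} by $\nabla\theta$ and integrating gives $\theta=0$, and then $h=0$. This recovers \cite{AP,ALP05}. Part (i) with $A_j=I$ extends \cite{CY} to $q=2$. With $\bb_j=-\nabla\log\gamma_j$ it gives the uniqueness statement of \cite{NRT}. That paper also gives a reconstruction procedure, which we do not.
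\end{rem*}

Our second theorem concerns individual solutions. Here $\Omega$ may be unbounded, and its boundary may be irregular.

\begin{thm}\label{thm:absorb}
Let $(A,\bb)$ be admissible on a simply connected domain $\Omega\subset\R^2$, let $u$ be a solution of \eqref{eq:E}, and let $0<\eps<1$. Then there are real measurable functions $\alpha_1,\alpha_2$, depending on $u$, such that
\[ |\alpha_1|\le\eps,\qquad |\alpha_2|\le\frac{\|\bb\|_{L^2(\Omega)}^2}{\eps\delta}, \]
and
\[ \Div\big([(1+\alpha_1)A+\alpha_2J]\nabla u\big)=0\quad\text{in }\Omega. \]
\end{thm}

Hence every property of a single solution that holds for all uniformly elliptic equations without drift also holds for \eqref{eq:E} in simply connected domains, with ellipticity constants depending only on $\delta$ and $\|\bb\|_{L^2}$. We record three consequences.

\begin{cor}\label{cor:absorb}
Let $(A,\bb)$ be admissible on a domain $\Omega$, and let $u$ be a solution of \eqref{eq:E}.
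\begin{enumerate}
\item[\rm(i)] If $\Omega$ is simply connected, then $u=\re\Phi\circ\chi$, where $\Phi$ is holomorphic in $\Omega$ and $\chi:\Omega\to\Omega$ is a $K$-quasiconformal homeomorphism with $K\le C(\delta)(1+\|\bb\|^2_{L^2(\Omega)})$.
\item[\rm(ii)] If $\Omega=\R^2$ and $u$ is bounded below, then $u$ is constant.
\item[\rm(iii)] If $u(z)=O(|z-z_0|^N)$ for some $z_0\in\Omega$ and all $N$, then $u=0$. If $\nabla u=0$ on a set of positive measure, then $u$ is constant.
\end{enumerate}
\end{cor}

\begin{rem*}
The following examples, all with $A=I$, show that the hypotheses of Theorem \ref{thm:absorb} are needed.

(i) Weak $L^2$ cannot replace $L^2$. The function $u=|x|^2$ solves \eqref{eq:E} with $\bb=2x/|x|^2$ and has a strict interior minimum.

(ii) The class $W^{1,2}$ cannot replace $W^{1,2+}$. The unbounded function $u=\ln|\ln|x||$ is a $W^{1,2}$-solution in $B_{1/e}$ with $\bb=-x/(|x|^2\ln|x|)\in L^2$; see \cite{Fil,Kwon}.

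(iii) Simple connectivity cannot be dropped. In $B_{1/2}\setminus\{0\}$, the function $u=1/|\ln|x||$ solves \eqref{eq:E} with $\bb=2x/(|x|^2|\ln|x||)\in L^2$. For a uniformly elliptic equation without drift, the origin would be a removable singularity and an interior minimum.
\end{rem*}

\section{A conservation law for the equation \eqref{eq:E}}\label{sec:law}

In this section we remove the drift at the price of a degenerate leading coefficient.

\begin{lem}\label{lem:weight}
Let $(A,\bb)$ be admissible on a disc $B$. Then there are $\phi\in W^{1,2}_0(B)$ and $H\in W^{1,2-}(B)$ such that
\begin{equation}\label{eq:law}
J\nabla H=e^\phi(A^T\nabla\phi+\bb).
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $\bb$ is bounded. For every domain $E\subset B$, the operator $L:W^{1,2}_0(E)\to W^{-1,2}(E)$ is invertible \cite[Theorem 8.3]{GT}, and hence so is its adjoint. Let $\rho\in1+W^{1,2}_0(B)$ solve $\Div(A^T\nabla\rho+\rho\bb)=0$. Then $\rho\in C(\overline B)$ by \cite[Theorem 8.29]{GT}. On a component $E$ of $\{\rho<0\}$, the function $\rho$ would be a nonzero element of $W^{1,2}_0(E)$ in the kernel of the adjoint. Hence $\rho\ge0$, and Harnack's inequality \cite[Theorem 8.20]{GT} gives $\rho>0$ on $\overline B$. Put $\phi=\log\rho$. Testing the equation with $1-1/\rho$ gives $\int_B(A^T\nabla\phi+\bb)\cdot\nabla\phi\,dx=0$, so that
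\[ \|\nabla\phi\|_{L^2(B)}\le\delta^{-1}\|\bb\|_{L^2(B)}. \]

In general, apply this to $\bb_n=\bb1_{\{|\bb|\le n\}}$. Along a subsequence, $\phi_n\to\phi$ weakly in $W^{1,2}_0(B)$ and almost everywhere. By Trudinger's inequality, $e^{\phi_n}$ is bounded in $L^4(B)$, so it converges to $e^\phi$ in $L^2(B)$. Therefore $e^\phi(A^T\nabla\phi+\bb)$ is divergence free. This field lies in $L^s(B)$ for all $s<2$, so it has a stream function $H\in W^{1,2-}(B)$.
\end{proof}

Given $\phi$ and $H$ satisfying \eqref{eq:law}, we set
\begin{equation}\label{eq:sigma}
\sigma:=e^\phi A+HJ.
\end{equation}
The entries of $\sigma$ lie in $L^q$ for all $q<\infty$. If $E\subset B$ is open, $u\in W^{1,2+}(E)$ and $g\in W_0^{1,2-}(E)$, then $e^{\pm\phi}g$ and $Hg$ belong to $W^{1,2-}_0(E)$. In particular $\int_EJ\nabla u\cdot\nabla(Hg)\,dx=0$, and we obtain
\begin{equation}\label{eq:identity}
\cB_E(u,e^\phi g)=\int_Ee^\phi A\nabla u\cdot\nabla g+g\,J\nabla H\cdot\nabla u\,dx=\int_E\sigma\nabla u\cdot\nabla g\,dx.
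\end{equation}
Thus the equations $Lu=0$ and $\Div(\sigma\nabla u)=0$ are equivalent for $u\in W^{1,2+}_{\rm loc}$.

The next proposition is due to Lee \cite{Lee}. We include the short proof that \eqref{eq:identity} provides.

\begin{prop}\label{prop:dir}
Let $(A,\bb)$ be admissible on $\Omega$.
\begin{enumerate}
\item[\rm(i)] If $u$ is a solution and $E\Subset\Omega$ is open, then $\max_{\overline E}u=\max_{\partial E}u$.
\item[\rm(ii)] If $\Omega$ is bounded and Lipschitz, then there is $p_0=p_0(\delta,\Omega)>2$ such that $L:W^{1,p}_0(\Omega)\to W^{-1,p}(\Omega)$ and its adjoint $L^*:W^{1,p'}_0(\Omega)\to W^{-1,p'}(\Omega)$ are invertible for $2<p<p_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Extend $(A,\bb)$ by $(I,0)$ and apply Lemma \ref{lem:weight} on a large disc. For (i), let $m>\max_{\partial E}u$ and take $g=(u-m)_+$ in \eqref{eq:identity}. This gives $\int_Ee^\phi A\nabla g\cdot\nabla g\,dx=0$, so $g=0$ in $E$.

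For (ii), the operator $-\Div(A\nabla\,\cdot):W^{1,p}_0\to W^{-1,p}$ is invertible for $2\le p<p_0(\delta,\Omega)$ by Gr\"oger \cite{Gro}. The map $u\mapsto\bb\cdot\nabla u$ between these spaces has norm at most $C\|\bb\|_{L^2}$. It is compact for bounded $\bb$, and hence for all $\bb\in L^2$. So $L$ is Fredholm of index zero. Taking $g=u$ in \eqref{eq:identity} shows that it is injective.
\end{proof}

\section{Exponentially growing solutions}\label{sec:cgo}

Throughout this section we work in the whole plane, under the following hypothesis.

\begin{assump}\label{ass}
The pair $(A,\bb)$ is admissible on $\C$. The functions $\phi\in W^{1,2}(\C)$ and $H\in W^{1,2-}_{\rm loc}(\C)$ satisfy \eqref{eq:law}. Outside $B_{3/4}$ we have $A=I$ and $\phi=H=0$.
\end{assump}

Let $\sigma$ be given by \eqref{eq:sigma}. We call $\omega=u+iv\in W^{1,2+}_{\rm loc}$ \emph{$\sigma$-holomorphic} if
\[ \nabla v=J\sigma\nabla u\quad\text{a.e.} \]
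Such functions form a real vector space containing the constants, and they are holomorphic for $|z|>3/4$. By \eqref{eq:identity}, their real parts solve $Lu=0$. Conversely, a solution $u\in W^{1,p}(B_1)$, $p>2$, has a conjugate $v$, unique up to a constant, and $\|\nabla v\|_{L^q(B_1)}\le C\|\nabla u\|_{L^p(B_1)}$ for $2<q<p$.

We need the following factorization theorem of Iwaniec--\v Sver\'ak \cite[Theorem 1]{IS}.

\begin{thm}\label{thm:IS}
Let $B$ be a disc and $\omega\in W^{1,2}(B;\C)$. Suppose that $|D\omega|^2\le K\det D\omega$ a.e., where $1\le K\in L^1(B)$. Then $\omega=\Phi\circ\chi$, where $\chi$ is a homeomorphism of $B$ onto a plane domain and $\Phi$ is holomorphic.
\end{thm}

\begin{lem}\label{lem:zeros}
Let $\omega$ be $\sigma$-holomorphic in $\C$. Then $\omega$ is constant or open. Suppose in addition that $e^{-kz}\omega(z)\to c$ as $z\to\infty$, for some $k,c\in\C$. If $c=0$, then $\omega=0$. If $c\ne0$, then $\omega$ has no zeros.
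\end{lem}

\begin{proof}
The assertions are clear for constants, so let $\omega$ be nonconstant. We have
\[ \det D\omega=\sigma\nabla u\cdot\nabla u\ge\delta e^\phi|\nabla u|^2,\qquad |D\omega|^2\le(1+|\sigma|^2)|\nabla u|^2. \]
Since $e^{-\phi}(1+|\sigma|^2)$ is locally integrable, Theorem \ref{thm:IS} applies on every large disc. Hence $\omega$ is open and discrete. The homeomorphism $\chi$ preserves orientation, because $\omega$ is holomorphic for $|z|>1$. Thus the argument principle holds for $\omega$.

The function $e^{-kz}\omega$ is holomorphic at infinity and not identically zero there. Let $n\ge0$ be its order of vanishing at infinity. The winding number of $\omega$ on large circles is $-n$, and it counts the zeros of $\omega$. Hence $n=0$ and there are no zeros.
\end{proof}

Let $X:=W^{1,2}(\T;\C)$ and $Y:=W^{1,2}(\T;\R)$. The harmonic extension of $f\in Y$ lies in $H^{3/2}(B_1)\subset W^{1,4}(B_1)$. So Proposition \ref{prop:dir} gives a solution $u_f\in W^{1,p}(B_1)$ with boundary values $f$, for a fixed $p>2$. Let $v_f$ be its conjugate with mean zero on $\T$, and put $\cH_\sigma f:=v_f|_\T$.

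\begin{prop}\label{prop:cgo}
For all $k,c\in\C$ there is a unique $\sigma$-holomorphic function $\omega_c(\cdot,k)$ in $\C$ such that $e^{-kz}\omega_c(z,k)\to c$ as $z\to\infty$. It has the form $\omega_c=cP+\bar cQ$, where $P$ and $Q$ are continuous in $(z,k)$ and smooth in $k$. The functions $U^\pm:=P\pm\overline Q$ satisfy
\begin{equation}\label{eq:dbar}
\partial_{\bar k}U^\pm=\pm\tau(k)\overline{U^\pm}
\end{equation}
for a smooth function $\tau$. The operator $\cH_\sigma$ determines $\tau$ and the values of $\omega_c$ for $|z|\ge1$.
\end{prop}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:zeros}. For existence we use a Toeplitz operator, as in the construction of Baker functions in \cite{SW}. Let $u_f^0+iv_f^0$ be the function $u_f+iv_f$ corresponding to $\sigma=I$. The difference of these two functions is holomorphic for $3/4<|z|<1$, bounded by $C\|f\|_Y$, continuous up to $\T$, and purely imaginary on $\T$. By reflection it extends holomorphically to $3/4<|z|<4/3$ with the same bound. Hence $\cH_\sigma-\cH_I$ is a compact operator on $Y$.

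Let $X_+\subset X$ consist of the functions whose negative Fourier coefficients vanish, and let $\Pi:X\to X_+$ be the orthogonal projection. Define the real-linear operator
\[ T_k:Y\times\R\to X_+,\qquad T_k(f,t):=\Pi\big[e^{-kz}(f+i\cH_\sigma f+it)\big]. \]
For $\sigma=I$ it is invertible, since $(f,t)\mapsto f+i\cH_If+it$ is an isomorphism onto $X_+$ and multiplication by $e^{-kz}$ is an automorphism of $X_+$. So in general $T_k$ is Fredholm of index zero.

Suppose that $T_k(f,t)$ is a constant $c$, and put $\omega=u_f+i(v_f+t)$ in $\overline{B_1}$. Then $e^{-kz}\omega|_\T$ is the trace of a holomorphic function $m$ on $\{|z|>1\}$ with $m(\infty)=c$, and $m$ is of class $W^{1,4}$ up to $\T$. Setting $\omega=e^{kz}m$ for $|z|>1$ gives a $\sigma$-holomorphic function in $\C$. If $c=0$, then $\omega=0$ by Lemma \ref{lem:zeros}. Thus $T_k$ is injective, and hence invertible. The choice $(f,t)=T_k^{-1}c$ produces $\omega_c$, and shows that its values for $|z|\ge1$ depend only on $\cH_\sigma$. Since $\omega_c$ is real-linear in $c$, it has the form $cP+\bar cQ$.

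The operator $T_k^{-1}$ is smooth in $k=k_1+ik_2$. Hence $\omega_c(\cdot,k)$ is smooth in $k$ with values in $W^{1,q}(B_R)$, for some $q>2$ and all $R$. Likewise $m$ is smooth in $k$ with values in the bounded holomorphic functions on $\{|z|>1\}$. In particular, the $k$-derivatives of $\omega_c$ are $\sigma$-holomorphic, and those of $m$ vanish at infinity. Define $\tau_0(k)$ and $\tau(k)$ by the expansion
\[ \omega_c(z,k)=e^{kz}\Big(c+\frac{\tau_0c+\bar\tau\bar c}{z}+O(z^{-2})\Big). \]
Then $e^{-kz}(\partial_{k_1}\omega_c+\partial_{k_2}\omega_{ic})\to2\bar\tau\bar c$ as $z\to\infty$. By uniqueness, $\partial_{k_1}\omega_c+\partial_{k_2}\omega_{ic}=\omega_{2\bar\tau\bar c}$, that is,
\[ c\,\partial_{\bar k}P+\bar c\,\partial_kQ=c\,\tau Q+\bar c\,\bar\tau P\qquad\text{for all }c\in\C. \]
Therefore $\partial_{\bar k}P=\tau Q$ and $\partial_{\bar k}\overline Q=\tau\overline P$, which gives \eqref{eq:dbar}.
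\end{proof}

Note that
\begin{equation}\label{eq:reim}
\re\omega_c=\re(cU^+),\qquad \im\omega_c=\im(cU^-).
\end{equation}
Since $\omega_c$ has no zeros for $c\ne0$, we have $|P|\ne|Q|$ everywhere. At $k=0$ we have $P=1$ and $Q=0$. Hence $|P|>|Q|$ on $\C^2$. Let $\log P$ be the continuous logarithm on $\C^2$ that vanishes at $k=0$. For $|c|=1$, put
\[ \lambda_c:=\log P+\Log\Big(1+\frac{\bar cQ}{cP}\Big),\qquad \lambda^\pm:=\log P+\Log\Big(1\pm\frac{\overline Q}{P}\Big). \]
These are the continuous logarithms of $\omega_c/c$ and $U^\pm$ that vanish at $k=0$. From the formulas we see that
\begin{equation}\label{eq:somec}
\lambda^\pm(z,k)\in\{\lambda_c(z,k):|c|=1\}\qquad\text{for all }z,k.
\end{equation}
As $z\to\infty$, we have $e^{-kz}\omega_c/c\to1$ uniformly for $|c|=1$ and $k$ in any disc $B_R$. For large $|z|$, the function $\lambda_c-kz$ is therefore the principal logarithm of this quantity, since this is true at $k=0$. Hence, for each $k$,
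\begin{equation}\label{eq:zinfty}
\sup_{|c|=1}|\lambda_c(z,k)-kz|\to0\qquad\text{as }z\to\infty.
\end{equation}

To describe the limit $k\to\infty$, write
\[ A=aG+\beta J, \]
where $a>0$ and $\beta$ are scalar functions and $G$ is symmetric and positive with $\det G=1$. By \eqref{eq:MJ} we have $(JG)^2=-I$, and the system $\nabla\im Z=JG\nabla\re Z$ is a uniformly elliptic Beltrami equation with compactly supported coefficient. Let $Z$ be its principal solution (see \cite[Chapter 5]{AIM} or \cite[Lemma 3.1]{ALP05}). It is a quasiconformal homeomorphism of $\C$, holomorphic for $|z|>3/4$, and
\begin{equation}\label{eq:Z}
Z(z)=z+O(1/z),\qquad JG\nabla Z=-i\nabla Z,\qquad Z_*G=I.
\end{equation}

The following proposition is the main step of the paper.

\begin{prop}\label{prop:asymp}
Under Assumption \ref{ass}, the following hold.
\begin{enumerate}
\item[\rm(i)] For every $z\in\C$, we have $\sup_{|c|=1}|\lambda_c(z,k)-kZ(z)|=o(|k|)$ as $k\to\infty$.
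\item[\rm(ii)] For almost every $z$ there is $k\in\mathbb N$ such that $\nabla\re\omega_1(z,k)\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
In this proof $C$ depends only on $\delta$, and further dependence is shown by subscripts. Constants with subscripts may also depend on the coefficients, but never on $k$ or $c$.

For a complex function $f$, define $f_Z$ and $f_{\bar Z}$ almost everywhere by $\nabla f=f_Z\nabla Z+f_{\bar Z}\nabla\overline Z$. Let $\|\cdot\|_*$ be the norm of $L^2(\C,\det DZ\,dx)$. Pointwise, $\det Df=(|f_Z|^2-|f_{\bar Z}|^2)\det DZ$, and $|\nabla f|^2$ is comparable to $(|f_Z|^2+|f_{\bar Z}|^2)\det DZ$ with constants depending on $\delta$.

Fix $\eps>0$. Let $a_0$ and $\beta_0$ be mollifications of $a$ and $\beta$ at a scale less than $1/4$, and put
\[ \gamma:=\frac{a+i(\beta-\beta_0)}{a_0},\qquad \mu:=\frac{1-\gamma}{1+\gamma}. \]
The values of $\gamma$ lie in a compact subset of the right half-plane that depends only on $\delta$. So $|\mu|\le\kappa$ for some $\kappa=\kappa(\delta)<1$. Also $\mu=0$ outside $B_1$, and $\mu\to0$ almost everywhere as the scale tends to zero. We fix the scale so that $\|\mu\|_*\le\eps$.

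\emph{Step 1: a modified conjugate.} Let $|c|=1$, $k\neq0$ and $\omega=u+iv=\omega_c(\cdot,k)$. Define
\[ y:=e^{-\phi}(v+Hu),\qquad w:=\frac{y+\beta_0u}{a_0},\qquad g:=u+iw. \]
Since $\nabla v=e^\phi(aJG-\beta I)\nabla u-H\nabla u$, we have
\[ \nabla y=(aJG-\beta I)\nabla u+ue^{-\phi}\nabla H-y\nabla\phi. \]
As $|u|+|y|+|w|\le C|g|$, it follows that
\begin{equation}\label{eq:w}
\nabla w=\frac{aJG+(\beta_0-\beta)I}{a_0}\nabla u+\mathbf E,\qquad|\mathbf E|\le\Psi|g|,
\end{equation}
where
\[ \Psi:=C\big(|\nabla\phi|+e^{-\phi}|\nabla H|+|\nabla a_0|+|\nabla\beta_0|\big). \]
The function $\Psi$ does not depend on $k$ or $c$, and $\Psi\in L^2(\C)$ by \eqref{eq:law}. Let $E_0$ be the coefficient of $\nabla\overline Z$ in $\mathbf E$. By \eqref{eq:Z} and \eqref{eq:w}, $w_{\bar Z}=i\gamma u_{\bar Z}+E_0$. Hence
\[ g_{\bar Z}=(1-\gamma)u_{\bar Z}+iE_0,\qquad\overline{g_Z}=(1+\gamma)u_{\bar Z}-iE_0, \]
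and so
\begin{equation}\label{eq:g}
|g_{\bar Z}|\le|\mu||g_Z|+2|E_0|.
\end{equation}

\emph{Step 2: the logarithm of $g$.} At each point, $g$ is obtained from $\omega\ne0$ by a real triangular matrix with diagonal entries $1$ and $e^{-\phi}/a_0$. These eigenvalues are positive, so $g/\omega\notin(-\infty,0]$. The definition of $w$ also gives
\begin{equation}\label{eq:ratio}
|g/\omega|+|\omega/g|\le Ce^{|\phi|}(1+|H|).
\end{equation}
Put
\[ s:=\lambda_c-kZ+\Log(g/\omega). \]
Then $g=ce^{kZ+s}$, and by \eqref{eq:ratio},
\begin{equation}\label{eq:N}
|\lambda_c-kZ-s|\le N:=C+|\phi|+|H|\in W^{1,1}_{\rm loc}(\C).
\end{equation}
On almost every line parallel to an axis, $\omega$, $\phi$, $H$ and $Z$ are locally absolutely continuous. The same is then true of $s$, and $\nabla s=\nabla g/g-k\nabla Z$. By \eqref{eq:w},
\begin{equation}\label{eq:dg}
|\nabla g|/|g|\le C|\nabla u|/|g|+\Psi.
\end{equation}
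Here $\nabla u\in L^q_{\rm loc}$ for some $q>2$. By \eqref{eq:ratio}, $1/|g|\in L^r_{\rm loc}$ for all $r<\infty$, since $\omega$ is continuous and has no zeros. Hence $s\in W^{1,2}_{\rm loc}(\C)$.

\emph{Step 3: the energy estimate.} For $|z|>1$ we have $g=\omega$. So $s$ is holomorphic there, and it vanishes at infinity by \eqref{eq:zinfty} and \eqref{eq:Z}. Stokes' theorem gives $\int_\C\det Ds\,dx=0$, that is, $\|s_Z\|_*=\|s_{\bar Z}\|_*<\infty$. Dividing \eqref{eq:g} by $|g|$, we get
\[ |s_{\bar Z}|\le|\mu||k|+\kappa|s_Z|+2|E_0/g|. \]
Therefore $(1-\kappa)\|s_{\bar Z}\|_*\le\eps|k|+C\|\Psi\|_{L^2}$, and so
\begin{equation}\label{eq:energy}
\|\nabla s\|_{L^2(\C)}\le C\eps|k|+C_\eps.
\end{equation}
The mean of $s$ over $\{1<|z|<2\}$ is zero. By Poincar\'e's inequality,
\begin{equation}\label{eq:sH1}
\|s\|_{W^{1,2}(B_R)}\le C_R(\eps|k|+C_\eps)\qquad\text{for }R\ge2.
\end{equation}

\emph{Step 4: proof of} (i). Fix $z_0\in\C$ and $0<r<1$, and put $M:=|s|+N$. By \eqref{eq:N}, for almost every $t\in(r,2r)$,
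\[ \max_{\partial B_t(z_0)}|\lambda_c-kZ|\le\int_{\partial B_t(z_0)}\Big(\frac{M}{2\pi t}+|\nabla M|\Big). \]
Averaging in $t$ and using \eqref{eq:sH1}, we find $t\in(r,2r)$ for which the left side is at most $C_{r,z_0}(\eps|k|+C_\eps)$. By Lemma \ref{lem:zeros}, $\lambda_c(\cdot,k)$ is an open map. So the maximum of $|\lambda_c(\cdot,k)-kZ(z_0)|$ over $\overline{B_t(z_0)}$ is attained on the boundary. Consequently
\[ \limsup_{k\to\infty}\ \sup_{|c|=1}\frac{|\lambda_c(z_0,k)-kZ(z_0)|}{|k|}\le\sup_{B_{2r}(z_0)}|Z-Z(z_0)|+C_{r,z_0}\,\eps. \]
The left side does not depend on $\eps$ or $r$. Letting $\eps\to0$ and then $r\to0$ proves (i).

\emph{Step 5: proof of} (ii). Let $S$ be the set where $\nabla\re\omega_1(\cdot,k)=0$ for all $k\in\mathbb N$. By \eqref{eq:dg}, $k|\nabla Z|\le|\nabla s|+\Psi$ almost everywhere on $S$. Dividing by $k$, using \eqref{eq:energy} and letting $k\to\infty$, we obtain $\|\nabla Z\|_{L^2(S)}\le C\eps$. Since $\eps$ is arbitrary and $\det DZ>0$ almost everywhere, $S$ is a null set.
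\end{proof}

\section{Proof of Theorem \ref{thm:inverse}}\label{sec:inverse}

Objects attached to the pair $(A_j,\bb_j)$ carry the index $j$. We extend both pairs by $(I,0)$ outside $\Omega$.

\begin{proof}[Proof of sufficiency]
It is enough to treat the map $F$ and the functions $\theta,h$ separately. Let $u\in W^{1,2+}(\Omega)$ and $g\in W^{1,2-}(\Omega)$. If $\theta=h=0$, a change of variables gives
\[ \cB^2_\Omega(u\circ F^{-1},g\circ F^{-1})=\cB^1_\Omega(u,g). \]
Composition with $F^{-1}$ preserves $W^{1,2\pm}(\Omega)$ and does not change traces, as one sees by first extending the functions to $\C$. Hence $\Lambda_1=\Lambda_2$. If $F$ is the identity, then
\[ \cB^2_\Omega(u,g)=\cB^1_\Omega(u,e^\theta g)+\int_\Omega J\nabla u\cdot\nabla(hg)\,dx. \]
Both $hg$ and $(e^\theta-1)g$ belong to $W^{1,2-}_0(\Omega)$. So the last integral vanishes, the two equations have the same solutions, and $\Lambda_1=\Lambda_2$.
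\end{proof}

\begin{proof}[Proof of necessity]
Suppose that $\Lambda_1=\Lambda_2$. After a dilation we may assume that $\overline\Omega\subset B_{1/2}$.

\emph{Step 1: reduction to Assumption \ref{ass}.} Let $\phi_j,H_j$ be given by Lemma \ref{lem:weight} on $B_1$, and put $\rho_j=e^{\phi_j}\in1+W^{1,2-}_0(B_1)$. By \eqref{eq:law}, $L_j^*\rho_j=0$ in $B_1$. We claim that $\rho_1=\rho_2$ outside $\Omega$.

Fix $p>2$ such that Proposition \ref{prop:dir}(ii) applies to both pairs, on $\Omega$ and on $B_1$. Let $\tilde\rho\in\rho_1+W^{1,p'}_0(\Omega)$ solve $L_2^*\tilde\rho=0$ in $\Omega$, and set $\tilde\rho=\rho_1$ in $B_1\setminus\Omega$. For $f\in C_c^\infty(B_1)$, let $u_j$ be the solution of $L_ju_j=0$ in $\Omega$ with the same trace as $f$. Then
\[ \cB^2_\Omega(f,\tilde\rho)=\cB^2_\Omega(u_2,\tilde\rho)=\Lambda_2(f,\rho_1)=\Lambda_1(f,\rho_1)=\cB^1_\Omega(u_1,\rho_1)=\cB^1_\Omega(f,\rho_1). \]
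Adding the integrals over $B_1\setminus\Omega$, we get $\cB^2_{B_1}(f,\tilde\rho)=\cB^1_{B_1}(f,\rho_1)=0$. So $\tilde\rho=\rho_2$ by uniqueness, which proves the claim.

In $B_1\setminus\overline\Omega$ the function $\rho_1=\rho_2$ is harmonic and positive. Hence $\phi_1=\phi_2$ and $\nabla H_1=\nabla H_2$ there, and these functions are smooth. Adding a constant to $H_2$, we may assume that $H_1=H_2$ for $1/2<|z|<1$. Choose $\eta\in C_c^\infty(B_{3/4})$ with $\eta=1$ near $\overline{B_{1/2}}$. Replace $\phi_j,H_j$ by $\eta\phi_j,\eta H_j$, and redefine
\[ \bb_j:=e^{-\phi_j}J\nabla H_j-A_j^T\nabla\phi_j\quad\text{in }\C. \]
This does not change $\bb_j$ in $B_{1/2}$. Outside $\Omega$ the two new drifts are equal, bounded and compactly supported. Both sets of coefficients now satisfy Assumption \ref{ass}.

\emph{Step 2: comparison outside $\Omega$.} Let $u\in W^{1,2+}(B_1)$ solve $L_1u=0$. Replace $u$ in $\Omega$ by the solution for $L_2$ with the same trace. Since $\Lambda_1=\Lambda_2$ and the coefficients agree outside $\Omega$, the new function is a solution for $L_2$ in $B_1$. Thus, for $f\in Y$, the solutions $u_f^1$ and $u_f^2$ agree in $B_1\setminus\Omega$. Their conjugates have the same gradient near $\T$, so $\cH_{\sigma_1}=\cH_{\sigma_2}$.

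By Proposition \ref{prop:cgo}, the function $\tau$ is the same for both pairs, and $\omega^1_c=\omega_c^2$ for $|z|\ge1$. By the preceding paragraph, their real parts agree in all of $\C\setminus\Omega$. So $U_1^+=U_2^+$ there, by \eqref{eq:reim}. By \eqref{eq:somec} and Proposition \ref{prop:asymp},
\begin{equation}\label{eq:kinfty}
\lambda_j^\pm(z,k)=kZ_j(z)+o(|k|)\qquad\text{as }k\to\infty,\text{ for every }z\in\C.
\end{equation}
Since $\re\lambda_j^+=\ln|U_j^+|$, it follows that $Z_1=Z_2$ in $\C\setminus\Omega$. Hence
\[ F:=Z_2^{-1}\circ Z_1 \]
is quasiconformal and equals the identity outside $\Omega$. If the symmetric parts of $A_1$ and $A_2$ are proportional, then $G_1=G_2$, so $Z_1=Z_2$ and $F$ is the identity.

\emph{Step 3: comparison inside $\Omega$.} We follow the topological argument of \cite{AP} to prove that
\begin{equation}\label{eq:same}
\omega^1_c(z,k)=\omega_c^2(F(z),k)\qquad\text{for all }z,k,c.
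\end{equation}
Fix a sign, a point $z$, and $k_0\ne0$. By \eqref{eq:somec} and \eqref{eq:zinfty}, the continuous map $\zeta\mapsto\lambda_2^\pm(\zeta,k_0)$ differs from $k_0\zeta$ by a bounded function. By Brouwer's theorem it is onto. Choose $\zeta$ with $\lambda_2^\pm(\zeta,k_0)=\lambda_1^\pm(z,k_0)$. Then the smooth function
\[ d(k):=\lambda_1^\pm(z,k)-\lambda_2^\pm(\zeta,k) \]
vanishes at $0$ and at $k_0$. By \eqref{eq:dbar}, $\partial_{\bar k}\lambda_j^\pm=\pm\tau\exp(-2i\im\lambda_j^\pm)$, so that $|\partial_{\bar k}d|\le2|\tau||d|$. On any disc, let $\Theta$ be the Cauchy transform of the bounded function $\partial_{\bar k}d/d$, taken to be zero where $d=0$. Then $\Theta$ is continuous and $e^{-\Theta}d$ is holomorphic in the disc. So the argument principle holds for $d$.

If $Z_1(z)\ne Z_2(\zeta)$, then \eqref{eq:kinfty} shows that $d$ has winding number one on large circles. This is impossible, because $d$ has two zeros. Hence $\zeta=F(z)$, and $U_1^\pm(z,k_0)=U_2^\pm(F(z),k_0)$. The same identity is trivial for $k_0=0$. Now \eqref{eq:same} follows from \eqref{eq:reim}.

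\emph{Step 4: identification of the coefficients.} Write $\omega^2_1(\cdot,k)=u+iv$, so that $\nabla v=J\sigma_2\nabla u$. By \eqref{eq:same}, the chain rule and \eqref{eq:MJ}, we also have $\nabla v=J(F_*\sigma_1)\nabla u$. Proposition \ref{prop:asymp}(ii) then shows that $F_*\sigma_1-\sigma_2$ is singular almost everywhere. By \eqref{eq:Z} and \eqref{eq:MJ}, $F_*G_1=G_2$ and $F_*J=J$. So this difference has the form $t_1G_2+t_2J$ with real $t_1,t_2$, and its determinant is $t_1^2+t_2^2$. We conclude that
\[ \sigma_2=F_*\sigma_1\quad\text{a.e. in }\C. \]

Put $A=F_*A_1$, $\bb=F_*\bb_1$, $\phi=\phi_1\circ F^{-1}$ and $H=H_1\circ F^{-1}$. By the chain rule and \eqref{eq:MJ}, these satisfy \eqref{eq:law}. Define
\[ \theta:=\phi-\phi_2\in W^{1,2}(\C),\qquad h:=e^{-\phi_2}(H-H_2)\in W^{1,2-}_{\rm loc}(\C). \]
The identity $\sigma_2=F_*\sigma_1$ reads $A_2=e^\theta A+hJ$. Comparing symmetric and antisymmetric parts, we see that $\theta$ and $h$ are bounded and vanish outside $\Omega$. Using \eqref{eq:law} for both pairs, and $A_2^T=e^\theta A^T-hJ$, we find
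\begin{align*}
J\nabla h&=-hJ\nabla\phi_2+e^\theta(A^T\nabla\phi+\bb)-(A_2^T\nabla\phi_2+\bb_2)\\
&=e^\theta(A^T\nabla\theta+\bb)-\bb_2.
\end{align*}
This is the second identity in \eqref{eq:gauge}, and it shows that $\nabla h\in L^2$. Since $\Omega$ is Lipschitz, $\theta$ and $h$ belong to $W^{1,2}_0(\Omega)$. Theorem \ref{thm:inverse} is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inverse}]
In both cases \eqref{eq:gauge} holds with $F$ equal to the identity. In case (i), the relation $A_1=e^\theta A_1+hJ$ forces $\theta=h=0$. In case (ii), we get $h=0$ and $e^{-\theta}\bb_2=\bb_1+a_1\nabla\theta$. Since $\theta$ and $1-e^{-\theta}$ lie in $W^{1,2}_0(\Omega)$ and both drifts are divergence free,
\[ \int_\Omega a_1|\nabla\theta|^2\,dx=\int_\Omega\bb_2\cdot\nabla(1-e^{-\theta})\,dx-\int_\Omega\bb_1\cdot\nabla\theta\,dx=0. \]
Hence $\theta=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:absorb}}\label{sec:absorb}

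Let $\Omega$, $u$ and $\eps$ be as in Theorem \ref{thm:absorb}. Put $\bV:=A\nabla u$ and $M:=\delta^{-1}\|\bb\|^2_{L^2(\Omega)}$. The theorem is the dual form of the following inequality.

\begin{prop}\label{prop:flux}
For every real $\psi\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:flux}
\Big|\int_\Omega\bV\cdot\nabla\psi\,dx\Big|\le\eps\int_\Omega|\bV\cdot\nabla\psi|\,dx+\frac M\eps\int_\Omega|J\nabla u\cdot\nabla\psi|\,dx.
\end{equation}
\end{prop}

\begin{proof}
The equation gives
\[ \Div\bV=\bb\cdot\nabla u,\qquad\Div(u\bV)=\bV\cdot\nabla u+u\,\bb\cdot\nabla u, \]
and both right sides are locally integrable. By Sard's theorem, for almost every $t\ne0$ the set $\{\psi=t\}$ is a finite union of disjoint smooth Jordan curves on which $\nabla\psi\neq0$. Since $\Omega$ is simply connected, each of these curves $\Gamma$ bounds a domain $E\Subset\Omega$. Let $\bn$ be its outer unit normal.

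Mollify $u$, $\bV$ and $u\bV$. By the coarea formula there is a subsequence along which, for almost every $t$, the mollifications of $\nabla u$, $\bV$ and $u\bV$ converge to these functions in $L^1(\{\psi=t\})$. For such $t$, the divergence theorem holds for $\bV$ and $u\bV$ on each $E$. Moreover, $u$ is absolutely continuous on $\Gamma$, and its tangential derivative has modulus $|J\nabla u\cdot\bn|$. Put
\[ S:=\int_\Gamma|\bV\cdot\bn|\,ds,\qquad T:=\int_\Gamma|J\nabla u\cdot\bn|\,ds,\qquad R:=\int_E|\bb\cdot\nabla u|\,dx. \]

The oscillation of $u$ on the closed curve $\Gamma$ is at most $T/2$. So there is a constant $u_0$ with $|u-u_0|\le T/4$ on $\Gamma$. By Proposition \ref{prop:dir}(i), the same bound holds in $E$. Therefore
\[ \delta\int_E|\nabla u|^2dx\le\int_\Gamma(u-u_0)\bV\cdot\bn\,ds-\int_E(u-u_0)\,\bb\cdot\nabla u\,dx\le\frac T4(S+R). \]
By the Cauchy--Schwarz inequality, $R^2\le\frac14MT(S+R)$. Solving this quadratic inequality, we obtain
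\[ \Big|\int_\Gamma\bV\cdot\bn\,ds\Big|\le R\le\frac{MT}4+\frac12\sqrt{MTS}\le\eps S+\frac M\eps T. \]
On each curve $\Gamma$ we have $\nabla\psi/|\nabla\psi|=\pm\bn$ with a constant sign. We sum over the components of $\{\psi=t\}$ and integrate in $t$. The coarea formula then gives \eqref{eq:flux}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:absorb}]
Equip $L^1(\Omega)\times L^1(\Omega)$ with the sum of the two norms. By \eqref{eq:flux}, the rule
\[ \Big(\eps\,\bV\cdot\nabla\psi,\ \frac M\eps J\nabla u\cdot\nabla\psi\Big)\longmapsto-\int_\Omega\bV\cdot\nabla\psi\,dx,\qquad\psi\in C_c^\infty(\Omega), \]
defines a linear functional of norm at most one on a subspace. By the Hahn--Banach theorem there are measurable functions $m_1,m_2$ with $|m_1|,|m_2|\le1$ such that
\[ -\int_\Omega\bV\cdot\nabla\psi\,dx=\int_\Omega\Big(\eps m_1\bV+\frac M\eps m_2J\nabla u\Big)\cdot\nabla\psi\,dx \]
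for all $\psi\in C_c^\infty(\Omega)$. The theorem follows with $\alpha_1=\eps m_1$ and $\alpha_2=Mm_2/\eps$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:absorb}]
For (i), take $\eps=1/2$ and put $\widetilde A=(1+\alpha_1)A+\alpha_2J$. Since $\Omega$ is simply connected, there is $v\in W^{1,2}_{\rm loc}(\Omega)$ with $\nabla v=(1+M)^{-1}J\widetilde A\nabla u$. The map $f=u+iv$ satisfies
\[ |Df|^2\le C(\delta)|\nabla u|^2,\qquad\det Df=\frac{\widetilde A\nabla u\cdot\nabla u}{1+M}\ge\frac{\delta|\nabla u|^2}{2(1+M)}. \]
So $f$ is $K$-quasiregular with $K$ as stated. The Stoilow factorization \cite[Section 5.5]{AIM} gives $f=\Phi\circ\chi$. The plane and the disc are not quasiconformally equivalent, so the Riemann mapping theorem allows us to take $\chi(\Omega)=\Omega$.

Part (ii) follows from (i) and Liouville's theorem for harmonic functions.

For (iii), apply (i) on discs contained in $\Omega$. The map $\chi^{-1}$ is locally H\"older continuous, so a zero of infinite order of $u$ gives one of $\re\Phi$. Also, $\det D\chi>0$ almost everywhere, and $\chi$ maps sets of positive measure to sets of positive measure. So if $\nabla u$ vanishes on a set of positive measure in the disc, then $\Phi'$ vanishes on such a set as well. In either case $u$ is constant in the disc. A chain of overlapping discs extends this to $\Omega$.
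\end{proof}

\end{document}
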